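\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsmath,amssymb}

\newcommand{\Rrr}{\mathbb{R}}
\newcommand{\Zzz}{\mathbb{Z}}
\newcommand{\qed}{\hfill\mbox{$\Box$}\vspace{\baselineskip}}
\newenvironment{proof}{\noindent {\bf Proof:}}{\qed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\av}{{\bf a}}
\newcommand{\bv}{{\bf b}}
\newcommand{\cv}{{\bf c}}
\newcommand{\dv}{{\bf d}}
\newcommand{\cd}{\cv\dv}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\KK}{{\mathcal K}}

\begin{document}

\title{Fat polytopal subdivisions of the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

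\begin{abstract}
We construct face-to-face subdivisions of the three-dimensional torus into
convex polytopes having $\Theta(N)$ vertices and cells, but $\Theta(N \log N)$
edges and two-dimensional faces. Hence the fatness of periodic tilings of
$\Rrr^{3}$ is unbounded, which answers a question of Ziegler. The same holds
for $3$-diagrams and for complete fans in $\Rrr^{4}$. It follows that every
linear inequality valid for the $f$-vectors of all $3$-diagrams is a
consequence of five inequalities known for $4$-polytopes.
\end{abstract}

\section{Introduction}

The face numbers of a subdivided surface are governed by Euler's formula: up to
a constant, there are as many edges as there are vertices and regions together.
In dimension three Euler's formula gives no such control over the faces of
intermediate dimension. In this paper we show that requiring the cells to be
convex does not restore it.

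Ehrenborg, Readdy and Slone~\cite{ERS} determined the flag $f$-vector of the
regular subdivision of a torus induced by a hyperplane arrangement. The first of
their closing questions asks for the right notion of a polytopal subdivision of
a manifold, and for a classification of the flag $f$-vectors of such
subdivisions. A flat torus has a natural candidate, namely the quotient of a
periodic face-to-face tiling of Euclidean space by convex polytopes. Work on
flag $f$-vectors of spheres and manifolds has produced lower bounds, such as
Karu's non-negativity theorem for the $\cd$-index~\cite{Karu} and its analogue
for simplicial manifolds due to Juhnke, Samper and Venturello~\cite{JSV}.
Already in dimension three, however, a classification must first decide whether
a certain upper bound exists.

The quantity in question is the {\em fatness}
$$ \frac{f_{1} + f_{2}}{f_{0} + f_{3}} , $$
introduced by Eppstein, Kuperberg and Ziegler~\cite{EKZ}. Whether it is bounded
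for $4$-polytopes is the main obstacle to describing their $f$-vectors and flag
$f$-vectors; see Bayer~\cite{Bayer}, Ziegler~\cite{Ziegler_ICM} and the fifth
problem in~\cite{Schmitt_Ziegler}. Ziegler~\cite{Ziegler_ICM} also raised the
question for face-to-face tilings of~$\Rrr^{3}$. His projected products of
polygons~\cite{Ziegler_products} are $4$-polytopes of fatness arbitrarily close
to~$9$, and their Schlegel diagrams give tilings of nearly the same fatness. We
know of no earlier subdivision into convex cells that does better.

More is known when the geometry is dropped. Eppstein, Kuperberg and Ziegler used
surfaces of large genus to build cell decompositions of the $3$-sphere whose
face posets are lattices and whose fatness is unbounded~\cite{EKZ}.
Hinman~\cite{Hinman} found examples that are both shellable and dual shellable,
with fatness growing like the inverse Ackermann function. Neither construction
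comes with a realization by convex cells.

We construct subdivisions into convex cells whose fatness grows like the
logarithm of the number of vertices. The construction is short. Rotate a point
repeatedly about a circle by the golden angle, and lower it by a large amount
after each step. This gives points $p_{0}, p_{1}, p_{2}, \ldots$ in $\Rrr^{3}$.
The $n$th cell is the convex hull of
$$ p_{n}, \: p_{n-1}, \: p_{n-2}, \: p_{n-3}, \: p_{n-5}, \: p_{n-8}, \:
   \ldots , $$
where one steps back by the Fibonacci numbers. The Fibonacci recursion is
exactly what makes these cells fit together face to face. There is one cell for
each vertex, and the $n$th cell has on the order of $\log n$ vertices. The way
in which each step rebuilds a long path for the next one was suggested by the
self-reproducing trees used in the analysis of path reversal~\cite{GST}.

In Section~\ref{section_construction} we complete these cells to a subdivision
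of a tetrahedron. In Section~\ref{section_consequences} we obtain polytopal
subdivisions of the $3$-torus, periodic tilings of $\Rrr^{3}$ and complete
rational fans in $\Rrr^{4}$ of unbounded fatness. In these tilings the average
tile has arbitrarily many vertices, and at the same time the average vertex lies
in arbitrarily many tiles. The examples supply the one extreme ray of Ziegler's
cone of $f$-vectors that had not been reached by convex cells. They are also
shellable and dual shellable, which improves Hinman's growth rate to a
logarithm.

We do not settle the problem for convex $4$-polytopes. Our results show that a
bound on their fatness cannot be derived from any property they share with all
$3$-diagrams or with all complete fans. We end with this and other open
questions.

\section{Preliminaries}
\label{section_preliminaries}

For standard terminology on polytopes we refer to~\cite{Ziegler_book}, and for
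subdivisions of point configurations to~\cite{DRS}.

\subsection{Polytopal subdivisions}

A {\em polytopal complex} $\Omega$ is a locally finite collection of convex
polytopes, closed under taking faces, such that any two members intersect in a
common face, possibly empty. We write $|\Omega|$ for the union of its members
and say that $\Omega$ {\em subdivides} $|\Omega|$. Members of dimension three
are called {\em cells}.

A {\em polytopal subdivision of the torus} $T^{3} = \Rrr^{3}/\Zzz^{3}$ is the
image of a $\Zzz^{3}$-periodic polytopal complex subdividing $\Rrr^{3}$, where
we require that each cell embeds in $T^{3}$ and that the images of any two faces
intersect in a common face. For instance, for an integer $r \geq 3$ the toric
arrangement given by $x_{i} \in \frac{1}{r}\Zzz$ and
$x_{i} - x_{j} \in \frac{1}{r}\Zzz$ subdivides $T^{3}$ into $6r^{3}$ tetrahedra.

By a {\em diagram} we mean a subdivision of a tetrahedron $\Delta$ into at least
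two cells, having the four triangles of $\Delta$ among its faces. We count the
exterior of $\Delta$ as one more cell. Each face meets the boundary of $\Delta$
in the simplex spanned by those vertices of $\Delta$ which it contains. Hence a
diagram is a regular cell decomposition of the $3$-sphere whose face poset is a
lattice. These are the $3$-diagrams of~\cite[Chapter~5]{Ziegler_book} with a
tetrahedral base. The Schlegel diagram of a $4$-polytope, based at a tetrahedral
facet, is a diagram with the same face lattice as the polytope.

We will build complexes one cell at a time.

\begin{lemma}
Let $\Omega$ be a finite polytopal complex and let $C$ be a polytope such that
$C \cap |\Omega|$ is a union of faces of $C$ that belong to $\Omega$. Then
$\Omega$ together with the faces of $C$ is a polytopal complex.
\label{lemma_gluing}
\end{lemma}
\begin{proof}
Let $F \in \Omega$ meet $C$. The convex set $C \cap F$ is a union of common
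faces of $C$ and $F$. One of them, say $G$, contains a relative interior point
of $C \cap F$. Since $G$ is a face of $C$, it contains all of $C \cap F$, and
so $C \cap F = G$. For a face $C'$ of $C$ we have $C' \cap F = C' \cap G$, which
is a face of both $C'$ and $F$.
\end{proof}

Suppose that a polytopal complex, or a polytopal subdivision of the torus, has a
tetrahedral cell $\Delta$. We may {\em insert} a diagram $D$ by replacing
$\Delta$ with an affine copy of~$D$; compare~\cite{Ziegler_ICM}. The result is
again polytopal, because every other face meets $\Delta$ in a proper face of
$\Delta$, and the proper faces of $\Delta$ belong to $D$.

\subsection{Face numbers and the $\cd$-index}

Let $f_{i}$ be the number of $i$-dimensional faces, and let $f_{03}$ be the
number of pairs consisting of a cell and one of its vertices. Diagrams and
subdivisions of $T^{3}$ both satisfy the Euler relation
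\begin{equation}
 f_{0} - f_{1} + f_{2} - f_{3} = 0 .
\label{equation_Euler}
\end{equation}
Inserting a diagram $D$ increases the $f$-vector by $f(D) - (4,6,4,2)$.

The whole flag $f$-vector is encoded by the $\cd$-index~\cite{Bayer_Klapper}.
Following~\cite{ERS}, write the $\cd$-index of a subdivision of $T^{3}$ as
$(\av-\bv)^{4} + \Phi$, where $(\av-\bv)^{2} = \cv^{2} - 2\dv$. Comparing
coefficients gives
\begin{equation}
 \Phi = f_{0} \cdot \dv\cv^{2} + (f_{1} - f_{0}) \cdot \cv\dv\cv
      + f_{3} \cdot \cv^{2}\dv
      + (f_{03} - 2f_{0} - 2f_{3}) \cdot \dv^{2} .
\label{equation_cd}
\end{equation}
Thus the fatness is large precisely when the coefficient of $\cv\dv\cv$ is large
compared with those of $\dv\cv^{2}$ and $\cv^{2}\dv$.

\subsection{Lifting points on a circle}

Let $v_{0}, \ldots, v_{N}$ be distinct points on a circle in $\Rrr^{2}$. Lift
them to points $p_{n} = (v_{n}, z_{n})$ in $\Rrr^{3}$. No three of the $v_{n}$
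are collinear, so any three of the $p_{n}$ span a non-vertical plane. Hence we
can choose the heights $z_{n}$ one after the other so that
\begin{equation}
 \mbox{$p_{n}$ lies strictly below every plane spanned by three of
       $p_{0}, \ldots, p_{n-1}$.}
\label{equation_heights}
\end{equation}
In particular, no four of the lifted points are coplanar.

We denote segments and triangles spanned by the points $v_{n}$ by their sets of
indices. Consider a triangulation of the convex polygon spanned by some of these
points. Its {\em lift} is the function on the polygon that is affine on each
triangle and takes the value $z_{n}$ at each vertex $v_{n}$. A diagonal of the
triangulation lies in two triangles, which have four vertices in all. Call the
diagonal a {\em valley} if the largest of these four indices is an endpoint of
the diagonal, and a {\em ridge} otherwise.

\begin{lemma}
If every diagonal of a triangulation is a valley then its lift is convex. If
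every diagonal is a ridge then its lift is concave. In both cases the triangles
are the maximal regions on which the lift is affine.
\label{lemma_lift}
\end{lemma}
\begin{proof}
Take four of the points, and let $d$ be the largest of their indices. Label the
others so that the segments $\{a,c\}$ and $\{b,d\}$ cross.
By~(\ref{equation_heights}) the point $p_{d}$ is below the plane through
$p_{a}$, $p_{b}$ and $p_{c}$. Hence the segment $p_{b}p_{d}$ passes strictly
below the segment $p_{a}p_{c}$. It follows that the lift is strictly convex
across a valley and strictly concave across a ridge. Finally, a piecewise linear
function on a convex polygon is convex when it is convex across every interior
edge, and similarly for concavity.
\end{proof}

\section{The Fibonacci complex}
\label{section_construction}

\subsection{The golden rotation}

Let $\varphi = (1+\sqrt{5})/2$ and $\sigma = 1 - \varphi = -1/\varphi$. Index
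the Fibonacci numbers by
$$ F_{0} = 1, \:\: F_{1} = 1, \:\: F_{2} = 2, \:\: F_{3} = 3, \:\: F_{4} = 5,
   \:\: F_{5} = 8, \:\: \ldots $$
Since $\sigma^{2} = \sigma + 1$, induction on $j$ gives
\begin{equation}
 F_{j} \cdot \varphi + \sigma^{j+1} = F_{j+1} .
\label{equation_Fibonacci}
\end{equation}
Fix $N \geq 3$. Identify the circle with $\Rrr/\Zzz$, and for $0 \leq n \leq N$
let $v_{n}$ be the point $n \varphi$. Lift these points to $p_{0},\ldots,p_{N}$
as in~(\ref{equation_heights}). Let $Q_{n}$ be the polygon
$\conv(v_{0}, \ldots, v_{n})$.

For $n \geq 1$ let $k(n)$ be the index $k$ such that $F_{k} \leq n < F_{k+1}$.
When $n \geq 3$ is fixed we write $k = k(n)$, so that $k \geq 3$, and we set
$$ a_{j} = n - F_{j} \:\: \mbox{ for } 1 \leq j \leq k ,
   \qquad a_{k+1} = n . $$
The next lemma is a case of the classical theory behind the three-distance
theorem~\cite{Sos}.

\begin{lemma}
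Let $3 \leq n \leq N$.
\begin{enumerate}
\item[(i)] The points with indices $a_{1}, \ldots, a_{k+1}$ lie on the circle in
the cyclic order
$$ a_{2}, \: a_{4}, \: a_{6}, \: \ldots, \: a_{5}, \: a_{3}, \: a_{1} , $$
that is, the even subscripts in increasing order followed by the odd subscripts
in decreasing order.
\item[(ii)] The segment $\{a_{k-1},a_{k}\}$ is a side of $Q_{n-1}$, and $Q_{n}$
is obtained from $Q_{n-1}$ by attaching the triangle
$e_{n} = \{a_{k-1},a_{k},n\}$ along this side.
\end{enumerate}
\label{lemma_rotation}
\end{lemma}
\begin{proof}
Measure positions on the circle from $v_{n}$. By~(\ref{equation_Fibonacci}), for
$j \leq k$ the point with index $a_{j}$ has position $\sigma^{j+1}$. Part~(i)
follows from
$$ \sigma^{3} < \sigma^{5} < \cdots < 0 < \cdots < \sigma^{4} < \sigma^{2}
   < \sigma^{3} + 1 . $$

For (ii) we must show that none of $v_{0}, \ldots, v_{n-1}$ has a position
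strictly between $\sigma^{k}$ and $\sigma^{k+1}$. Consider the lattice
$$ \Lambda = \{ (d,y) \in \Zzz \times \Rrr \: : \: y + d\varphi \in \Zzz \} . $$
The point $v_{n-d}$ has position $y$ exactly when $(d,y) \in \Lambda$. The
vectors $w_{j} = (F_{j}, \sigma^{j+1})$ lie in $\Lambda$ and satisfy the
Fibonacci recursion. Since $w_{1} - w_{0} = (0,1)$, the vectors $w_{0}$ and
$w_{1}$ form a basis of $\Lambda$, and hence so do $w_{k-1}$ and $w_{k}$.

Let $(d,y) = \alpha w_{k-1} + \beta w_{k}$ be a lattice point with
$1 \leq d \leq n$. As $0 < d < F_{k-1} + F_{k}$, exactly one of the integers
$\alpha$ and $\beta$ is positive. If $\alpha \geq 1$ and $\beta \leq 0$ then
$y/\sigma^{k} = \alpha + \beta\sigma \geq 1$. If $\alpha \leq 0$ and
$\beta \geq 1$ then $y/\sigma^{k+1} = \alpha/\sigma + \beta \geq 1$. The numbers
$\sigma^{k}$ and $\sigma^{k+1}$ have opposite signs, so in neither case is $y$
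strictly between them.
\end{proof}

Let $R_{n}$ be the convex polygon with vertices $a_{1}, \ldots, a_{k+1}$. By
Lemma~\ref{lemma_rotation}~(i) its sides are $\{a_{1},a_{2}\}$,
$\{a_{k},a_{k+1}\}$ and $\{a_{j},a_{j+2}\}$ for $1 \leq j \leq k-1$. We need two
triangulations of $R_{n}$. The {\em zigzag} consists of the triangles
$$ \{a_{j}, a_{j+1}, a_{j+2}\} \qquad \mbox{for } 1 \leq j \leq k-1 , $$
the last of which is $e_{n}$. The {\em fan} joins the vertex $n$ to the sides
that do not contain it. Its triangles are
$$ \{n, a_{1}, a_{2}\} \qquad \mbox{and} \qquad
   \{n, a_{j-1}, a_{j+1}\} \:\: \mbox{ for } 2 \leq j \leq k-1 . $$

\subsection{A sequence of triangulations}

For $j \geq 1$ and $m \geq F_{j+1}$ define the triangle
$$ t(m,j) = \{ m, \: m - F_{j-1}, \: m - F_{j+1} \} . $$
Different pairs $(m,j)$ give different triangles. Since $F_{0} = F_{1}$, the fan
of $R_{n}$ consists of $t(n,1), \ldots, t(n,k-1)$. The key observation is that
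the zigzag is made of pieces of earlier fans. Indeed, the Fibonacci recursion
gives
\begin{equation}
 t(n - F_{j}, j) = \{ n - F_{j}, \: n - F_{j+1}, \: n - F_{j+2} \}
                 = \{a_{j}, a_{j+1}, a_{j+2}\}
\label{equation_key}
\end{equation}
for $1 \leq j \leq k-2$. So we regard $t(m,j)$ as created at time $m$ and removed
at time $m + F_{j}$. For $2 \leq n \leq N$ put
\begin{eqnarray*}
 \TT_{n} & = & \{ t(m,j) \: : \: j \geq 1, \:\:
                  F_{j+1} \leq m \leq n < m + F_{j} \} , \\
 \UU_{n} & = & \{ \{0,1,2\}, e_{3}, \ldots, e_{n} \} .
\end{eqnarray*}

\begin{proposition}
Both $\TT_{n}$ and $\UU_{n}$ are triangulations of $Q_{n}$. For $n \geq 3$ the
set $\TT_{n-1} \cup \{e_{n}\}$ is a triangulation of $Q_{n}$ containing the
zigzag of $R_{n}$, and $\TT_{n}$ is obtained from it by replacing the zigzag
with the fan.
\label{proposition_triangulations}
\end{proposition}
\begin{proof}
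Both $\TT_{2}$ and $\UU_{2}$ consist of the single triangle
$t(2,1) = \{0,1,2\}$. Let $n \geq 3$. By induction and
Lemma~\ref{lemma_rotation}~(ii), the sets $\UU_{n}$ and
$\TT_{n-1} \cup \{e_{n}\}$ triangulate $Q_{n}$.

The triangles in $\TT_{n-1}$ but not in $\TT_{n}$ are the $t(m,j)$ with
$m = n - F_{j}$ and $m \geq F_{j+1}$. The last condition says
$F_{j+2} \leq n$, that is, $j \leq k-2$. By~(\ref{equation_key}) these are the
triangles of the zigzag other than $e_{n}$. The triangles in $\TT_{n}$ but not
in $\TT_{n-1}$ are the $t(n,j)$ with $j \leq k-1$, and these form the fan. The
zigzag and the fan triangulate the same polygon using the same vertices, so
$\TT_{n}$ is a triangulation.
\end{proof}

\begin{example}
{\rm
The first nine points lie on the circle in the order $0,5,2,7,4,1,6,3,8$. The
first steps are as follows.
$$
\begin{array}{c|l|l|c|l}
 n & \mbox{vertices of } R_{n} & \mbox{removed} & e_{n} & \mbox{created} \\
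 \hline
 3 & 3,2,1,0     & 210           & 310 & 321, \: 320 \\
 4 & 4,3,2,1     & 321           & 421 & 432, \: 431 \\
 5 & 5,4,3,2,0   & 432, \: 320   & 520 & 543, \: 542, \: 530 \\
 6 & 6,5,4,3,1   & 543, \: 431   & 631 & 654, \: 653, \: 641 \\
 7 & 7,6,5,4,2   & 654, \: 542   & 742 & 765, \: 764, \: 752 \\
 8 & 8,7,6,5,3,0 & 765, \: 653, \: 530 & 830 & 876, \: 875, \: 863, \: 850
\end{array}
$$
The three triangles removed at time $8$ were created at three different times,
namely $7$, $6$ and~$5$.
}
\label{example_small}
\end{example}

\subsection{The cells}

For $3 \leq n \leq N$ define the polytope
$$ C_{n} = \conv( p_{n}, \: p_{n-F_{1}}, \: p_{n-F_{2}}, \: \ldots, \:
                  p_{n-F_{k}} ) . $$

\begin{lemma}
The polytope $C_{n}$ is the region over $R_{n}$ bounded above by the lift of the
zigzag and below by the lift of the fan. It is a simplicial $3$-polytope with
$k+1$ vertices, and its facets are the lifted triangles of the zigzag and of the
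fan.
\label{lemma_cell}
\end{lemma}
\begin{proof}
Every diagonal of the fan contains the largest index $n$, so it is a valley. The
diagonals of the zigzag are $\{a_{j+1},a_{j+2}\}$ for $1 \leq j \leq k-2$. Such
a diagonal lies in a triangle with third vertex $a_{j}$, and
$a_{j} > a_{j+1} > a_{j+2}$. Hence it is a ridge.

By Lemma~\ref{lemma_lift} the lift of the zigzag is concave and the lift of the
fan is convex. They agree on the boundary of $R_{n}$, so the first is at least
the second everywhere. The region between them is therefore a convex polytope
whose vertices are the $k+1$ lifted points, that is, it is $C_{n}$. It is
three-dimensional since $k+1 \geq 4$. The description of the facets follows from
the last statement of Lemma~\ref{lemma_lift}.
\end{proof}

Let $g_{n}$ be the lift of $\TT_{n}$ and let $u_{n}$ be the lift of $\UU_{n}$.
Let $\Omega_{2}$ consist of the faces of the triangle
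$\conv(p_{0},p_{1},p_{2})$. For $n \geq 3$ let the {\em Fibonacci complex}
$\Omega_{n}$ consist of all faces of $C_{3}, \ldots, C_{n}$.

\begin{proposition}
For $2 \leq n \leq N$ the collection $\Omega_{n}$ is a polytopal complex. It
contains the lifted triangles of $\TT_{n}$, we have $g_{n} \leq u_{n}$, and
$$ |\Omega_{n}| = \{ (x,z) \: : \: x \in Q_{n}, \:\:
                     g_{n}(x) \leq z \leq u_{n}(x) \} . $$
\label{proposition_complex}
\end{proposition}
\begin{proof}
The case $n = 2$ is clear. Let $n \geq 3$. By Lemma~\ref{lemma_rotation}~(ii)
the polygon $R_{n}' = R_{n} \cap Q_{n-1}$ is the union of the triangles of the
zigzag other than $e_{n}$. By Proposition~\ref{proposition_triangulations} and
Lemma~\ref{lemma_cell}, the cell $C_{n}$ is bounded below by $g_{n}$. It is
bounded above by $g_{n-1}$ over $R_{n}'$ and by $u_{n}$ over $e_{n}$.

By induction $|\Omega_{n-1}|$ lies over $Q_{n-1}$ and is bounded below by
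$g_{n-1}$. Hence $C_{n} \cap |\Omega_{n-1}|$ is the graph of $g_{n-1}$ over
$R_{n}'$. This is a union of facets of $C_{n}$ that belong to $\Omega_{n-1}$, so
$\Omega_{n}$ is a polytopal complex by Lemma~\ref{lemma_gluing}. The other
statements follow, since $u_{n} = u_{n-1}$ on $Q_{n-1}$ and $g_{n} = g_{n-1}$ on
$Q_{n-1} - R_{n}$.
\end{proof}

\begin{lemma}
The complex $\Omega_{N}$ has $N+1$ vertices and $N-2$ cells, and its number of
edges is
$$ E_{N} = \sum_{n=1}^{N} k(n) = N \log_{\varphi} N + O(N) . $$
\label{lemma_count}
\end{lemma}
\begin{proof}
We claim that the edges are the pairs $\{n, n-F_{j}\}$ with $1 \leq n \leq N$
and $1 \leq j \leq k(n)$. Each such pair is an edge of the fan of $R_{n}$, or of
the initial triangle when $n \leq 2$. Conversely, an edge of $C_{n}$ not
containing $n$ has the form $\{a_{j},a_{j+1}\}$ or $\{a_{j},a_{j+2}\}$, and its
indices differ by $F_{j-1}$ or $F_{j+1}$. This proves the claim. The estimate
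follows from $\varphi^{k-1} \leq F_{k} \leq \varphi^{k}$, which gives
$k(n) = \log_{\varphi} n + O(1)$.
\end{proof}

\noindent
{\bf Continuation of Example~\ref{example_small}}
The cell $C_{8}$ has six vertices and eight facets. It shares one upper facet
with each of $C_{7}$, $C_{6}$ and $C_{5}$. The complex $\Omega_{8}$ has $9$
vertices, $26$ edges, $24$ triangles and $6$ cells, and indeed
$9 - 26 + 24 - 6 = 1$.

\subsection{Completion to a diagram}

The lower boundary of $|\Omega_{N}|$ need not be convex. We repair this with one
more vertex. Choose a point $q$ that projects into the interior of $Q_{N}$ and
lies strictly below every plane spanned by three of $p_{0}, \ldots, p_{N}$. Let
$$ P = \conv(p_{0}, \ldots, p_{N}, q) . $$

\begin{lemma}
The complex $\Omega_{N}$, together with the faces of the $N-1$ tetrahedra joining
$q$ to the lifted triangles of $\TT_{N}$, is a subdivision of $P$.
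\label{lemma_cone}
\end{lemma}
\begin{proof}
Every diagonal of $\UU_{N}$ is the side along which some triangle $e_{n}$ was
attached to $Q_{n-1}$, so it is a ridge. By Lemma~\ref{lemma_lift} the function
$u_{N}$ is concave. Its graph is therefore the upper boundary of
$\conv(p_{0}, \ldots, p_{N})$, and also of $P$.

Take a segment from $q$ to another point of $P$. It projects into $Q_{N}$, so the
function $\delta = z - g_{N}(x)$ is defined along it, and $\delta(q) < 0$. The
segment is divided into finitely many pieces, on each of which $\delta$ is the
height above the plane of one lifted triangle of $\TT_{N}$. This height is an
affine function that is negative at $q$. If it vanishes somewhere on the piece,
it is strictly increasing. Hence $\delta$ has at most one zero on the segment,
and is negative before the zero and positive after it.

Thus distinct points on the graph of $g_{N}$ lie on distinct rays from $q$. The
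tetrahedra therefore form a simplicial complex, which meets $|\Omega_{N}|$
exactly in this graph. By Lemma~\ref{lemma_gluing} the union of the two
complexes is a polytopal complex, and it is contained in $P$.

It remains to see that it covers $P$. Every point of $P$ lies on a segment from
$q$ to a point $y$ on a facet of $P$ not containing $q$. The plane of this facet
is spanned by three of the $p_{n}$, so it passes above $q$. Hence $y$ is on the
upper boundary of $P$, and $\delta(y) \geq 0$. Up to the zero of $\delta$ the
segment lies in one of the tetrahedra. From there on it lies between the graphs
of $g_{N}$ and $u_{N}$, that is, in $|\Omega_{N}|$.
\end{proof}

We can now prove the main result.

\begin{theorem}
For every $N \geq 3$ there is a diagram $D_{N}$ with rational vertices, all of
whose two-dimensional faces are triangles, such that
$$ f_{0} = N + 6 , \qquad f_{3} \leq 10N + 22 , $$
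and each of $f_{1}$, $f_{2}$ and $f_{03}$ equals
$N \log_{\varphi} N + O(N)$. In particular, the fatness of $D_{N}$ is at least
$\frac{2}{11} \log_{\varphi} N - O(1)$.
\label{theorem_diagram}
\end{theorem}
\begin{proof}
No four of the points $p_{0}, \ldots, p_{N}, q$ are coplanar. Choose a
tetrahedron $\Delta$ with $P$ in its interior, such that this remains true when
the vertices $q_{1}, \ldots, q_{4}$ of $\Delta$ are included. Starting with the
subdivision of $P$ in Lemma~\ref{lemma_cone}, place the points
$q_{1}, \ldots, q_{4}$ one at a time. That is, join the new point to every facet
of the current polytope that is visible from it. By general position the current
polytope is simplicial and its facets are faces of the current subdivision.
Hence each step gives a subdivision of the new convex hull; see
\cite[Section~4.3]{DRS}. The last one is a diagram $D_{N}$ based on $\Delta$.

Before each of the four steps the polytope has at most $N+5$ vertices, and so at
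most $2N+6$ facets. Including the exterior, the number of cells is at most
$$ (N-2) + (N-1) + 4 \cdot (2N+6) + 1 = 10N + 22 . $$
Every edge not in $\Omega_{N}$ contains one of the five added vertices, so
$f_{1} = E_{N} + O(N)$. By~(\ref{equation_Euler}) the same holds for $f_{2}$. The
cell $C_{n}$ has $k(n)+1$ vertices and the other cells have four, so also
$f_{03} = E_{N} + O(N)$. Now apply Lemma~\ref{lemma_count}.

After Lemma~\ref{lemma_rotation}, the construction uses only the cyclic order of
the points $v_{n}$. We may therefore replace them by rational points on the unit
circle in the same cyclic order, and make all later choices rational.
\end{proof}

\section{Tori, fans and spheres}
\label{section_consequences}

\subsection{Subdivisions of the torus}

Insert $D_{N}$ into one tetrahedron of a fixed triangulation of the torus, for
instance the one from Section~\ref{section_preliminaries} with $r = 3$. The face
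numbers and $f_{03}$ then differ from those of $D_{N}$ by bounded amounts.
Together with~(\ref{equation_cd}) this gives the following result.

\begin{theorem}
There are polytopal subdivisions of the torus $T^{3}$ with $N + O(1)$ vertices
and $O(N)$ cells whose $\cd$-index is
$$ (\av-\bv)^{4} + N \log_{\varphi} N \cdot (\cv\dv\cv + \dv^{2}) + O(N) , $$
where the error term applies to each coefficient. In particular, the fatness of
polytopal subdivisions of $T^{3}$ is unbounded.
\label{theorem_torus}
\end{theorem}

Lifting to $\Rrr^{3}$ answers Ziegler's question. For a periodic tiling,
averages are taken over one period.

\begin{corollary}
For every constant $K$ there is a periodic face-to-face tiling of $\Rrr^{3}$ by
convex polytopes with fatness greater than $K$, in which the average number of
vertices of a tile and the average number of tiles at a vertex both exceed $K$.
\end{corollary}
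\begin{proof}
The two averages are $f_{03}/f_{3}$ and $f_{03}/f_{0}$, and both tend to infinity
with $N$.
\end{proof}

\begin{corollary}
There are complete rational fans in $\Rrr^{4}$ with $N+7$ rays, $O(N)$ maximal
cones and $N \log_{\varphi} N + O(N)$ cones of each of the dimensions two and
three.
\end{corollary}
\begin{proof}
Take a rational $4$-simplex with the origin in its interior. Insert $D_{N}$ into
one facet, and form the cones over the faces of the resulting complex.
\end{proof}

\subsection{The cone of $f$-vectors}

Besides the Euler relation, the $f$-vector of a $4$-polytope satisfies
\begin{equation}
\begin{array}{c}
 f_{0} \geq 5 , \qquad f_{3} \geq 5 , \qquad f_{1} \geq 2 f_{0} , \qquad
 f_{2} \geq 2 f_{3} , \\[1mm]
 2 \cdot (f_{1} + f_{2}) \geq 5 \cdot (f_{0} + f_{3}) - 10 ;
\end{array}
\label{equation_five}
\end{equation}
see~\cite{Bayer,Ziegler_ICM}. The $f$-vector $(5,10,10,5)$ of the simplex gives
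equality in all five. Hence the solutions of~(\ref{equation_Euler})
and~(\ref{equation_five}) form a set $(5,10,10,5) + \KK$, where $\KK$ is a cone.
Every non-zero vector of $\KK$ is a positive multiple of a vector
$(x, 1+x, 1+y, y)$ with $(x,y)$ in the pentagon
$$ 0 \leq x \leq 1 , \qquad 0 \leq y \leq 1 , \qquad x + y \leq 4/3 . $$
So the extreme rays of $\KK$ are spanned by
$$ (1,4,6,3), \quad (3,6,4,1), \quad (0,1,2,1), \quad (1,2,1,0), \quad
   (0,1,1,0) . $$
The first four have long been known to be limits of polytopes.

\begin{theorem}
\begin{enumerate}
\item[(i)] Every linear inequality, with or without a constant term, that holds
for the $f$-vectors of all diagrams is a consequence of~(\ref{equation_Euler})
and~(\ref{equation_five}).
\item[(ii)] Every vector in $\KK$ is a limit of positive multiples of $f$-vectors
of polytopal subdivisions of $T^{3}$.
\end{enumerate}
\label{theorem_cone}
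\end{theorem}
\begin{proof}
Let $\rho_{1}, \ldots, \rho_{5}$ be the five vectors above, scaled so that
$f_{1} - f_{0} = 1$. For a diagram $D$ put $s(D) = f_{1} - f_{0}$. For each $i$
there is a sequence of diagrams with $s(D) \to \infty$ and
$f(D)/s(D) \to \rho_{i}$. For the first four take Schlegel diagrams of stacked
polytopes, of their duals, of cyclic polytopes, and of duals of cyclic polytopes
with one vertex truncated. Each of these polytopes has a tetrahedral facet. For
the fifth take the diagrams $D_{N}$.

An inequality as in (i) holds at $(5,10,10,5)$, which is the $f$-vector of a
diagram. Dividing by $s(D)$ and passing to the limit shows that its linear part
is non-negative on each $\rho_{i}$. Hence it holds on all of
$(5,10,10,5) + \KK$. This proves (i).

For (ii) consider $\sum_{i} \lambda_{i} \rho_{i}$ with $\lambda_{i} \geq 0$. We
may assume this vector is non-zero. Pick a diagram $D^{(i)}$ from the $i$th
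sequence and put $s_{i} = s(D^{(i)})$. For large $M$ let
$m_{i} = \lfloor M \lambda_{i} / s_{i} \rfloor$. Choose a triangulation of
$T^{3}$ with at least $\sum_{i} m_{i}$ tetrahedra and with $O(\sum_{i} m_{i})$
faces in all. Insert $m_{i}$ copies of $D^{(i)}$ for each $i$, using different
tetrahedra. The resulting $f$-vector is
$$ \sum_{i} m_{i} \cdot f(D^{(i)}) + O\Bigl( \sum_{i} m_{i} \Bigr) , $$
with an absolute implied constant. Divide by $M$, let $M$ tend to infinity, and
then let each $s_{i}$ tend to infinity.
\end{proof}

The last inequality in~(\ref{equation_five}) is a theorem about polytopes.
Theorem~\ref{theorem_cone} neither uses it nor asserts it for general
subdivisions.

\subsection{Shellability}

A regular cell decomposition of the $3$-sphere is {\em shellable} if its cells
can be ordered so that each one, except the first and the last, meets the union
of its predecessors in a two-dimensional disc. It is {\em dual shellable} if the
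dual decomposition is shellable. Boundaries of $4$-polytopes have both
properties.

\begin{proposition}
The diagram $D_{N}$ is shellable and dual shellable.
\end{proposition}
\begin{proof}
Begin with the cells $C_{3}, \ldots, C_{N}$. By the proof of
Proposition~\ref{proposition_complex}, for $n \geq 4$ the cell $C_{n}$ meets its
predecessors in the graph of $g_{n-1}$ over the polygon $R_{n}'$, which is a
disc. Each of the points $q, q_{1}, \ldots, q_{4}$ in turn is joined to a
triangulated disc in the boundary of the complex built so far. Add these
tetrahedra following a shelling of that disc. Each of them meets its predecessors
in its base and at most two further facets, hence in a disc. End with the
exterior cell.

For the dual, order the vertices by a generic linear functional $\ell$. Let $v$
be a vertex other than the first and the last. Call an edge at $v$
{\em descending} if $\ell$ decreases along it from $v$, and {\em ascending}
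otherwise. Both kinds occur. A face containing $v$ and an earlier vertex contains
a descending edge; for the exterior cell apply this to $\Delta$. Hence the cell
dual to $v$ meets its predecessors in the union of the two-dimensional faces dual
to the descending edges.

Near $v$ the diagram is a fan of pointed cones with convex support. Intersect
this fan with the plane $\ell = \ell(v) - 1$. We obtain a subdivision of a convex
set into pointed polyhedra, whose vertices correspond to the descending edges.
The bounded edges of each polyhedron connect its vertices, and two polyhedra that
meet share a vertex. So the descending edges span a connected subgraph of the
link of $v$. The same is true of the ascending edges. Thus the boundary of the
dual cell is divided into two families of faces, each connected through shared
edges. By planar duality their common boundary is a single cycle, and so each
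family forms a disc.
\end{proof}

\section{Concluding remarks}

The construction leaves several questions.
\begin{itemize}
\item[(i)] Is the fatness of convex $4$-polytopes bounded? To lift $D_{N}$ to the
boundary of a polytope, each cell $C_{n}$ must lift into a hyperplane. This
imposes on the order of $N \log N$ linear conditions on $N+6$ heights. We know of
no realization of $D_{N}$ for large $N$ that admits a strictly convex lift.
\item[(ii)] How fast can the fatness of a polytopal subdivision with $N$ vertices
grow? For cell decompositions of the sphere whose face posets are lattices, it
can grow like a power of $N$~\cite{EKZ}. Can this happen with convex cells?
\item[(iii)] When $f_{0}$ and $f_{3}$ are negligible, Bayer's
inequalities~\cite{Bayer} confine the direction of $\Phi$ to the segment from
$\cv\dv\cv + \dv^{2}$ to $\cv\dv\cv + 4 \cdot \dv^{2}$.
Theorem~\ref{theorem_torus} reaches the first endpoint. Can polytopal
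subdivisions of $T^{3}$ reach the second? Almost all corners of their cells would
have to be simple.
\item[(iv)] A positive proportion of the cells of $D_{N}$ are tetrahedra. Is
there, for every $K$, a polytopal subdivision of $T^{3}$ in which every cell has
at least $K$ vertices and every vertex lies in at least $K$ cells?
\end{itemize}

Dimension three is the critical case for these questions. For polytopes of one
dimension higher the analogous ratio is easily seen to be unbounded: the join of
two $m$-gons is a $5$-polytope with $2m$ vertices, $2m$ facets and $m^{2} + 2m$
edges.

\newcommand{\journal}[6]{{\sc #1,} #2, {\it #3} {\bf #4} (#5), #6.}
\newcommand{\book}[4]{{\sc #1,} ``#2,'' #3, #4.}
\newcommand{\preprint}[3]{{\sc #1,} #2, preprint #3.}

\end{document}
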